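# Invertibility and one-dimensional spectra for analytic almost periodic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha$ be irrational, and let
$$(a\xi)_k=\sum_{m,n\in\mathbb Z}a_{mn}\,e^{2\pi i n\alpha k}\,\xi_{k-m}$$
be an operator on $\ell^2(\mathbb Z,\mathbb C^d)$ whose matrix coefficients $a_{mn}$ decay exponentially. Let $a(t)$ be obtained by multiplying $a_{mn}$ by $e^{mt_1+nt_2}$, and let $\Phi(t)$ be the logarithm of its Fuglede–Kadison determinant. Unless $\Phi\equiv-\infty$, this function is locally the maximum of finitely many affine functions with integer gradients, and $a(t)$ is invertible exactly where $\Phi$ is differentiable. This carries the basic theorems of Avila's global theory over to operators of infinite range. It follows that the Brown measure of every such operator is concentrated on a set of $\sigma$-finite length. For $t$ outside countably many lines, the spectrum of $a(t)$ is covered by countably many analytic arcs and a polar set. No arithmetic condition is imposed on $\alpha$.

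## Introduction

Much of what is known about analytic almost periodic operators with one frequency rests on Avila's global theory [A]. When the phase is made complex, the Lyapunov exponent becomes a piecewise affine function of its imaginary part, with quantized slopes. The corners of this function detect the spectrum. Avila, Jitomirskaya and Sadel [AJS] extended these theorems, and the continuity theorem of Bourgain and Jitomirskaya [BJ1], to cocycles of any finite dimension.

These results require a transfer matrix, and hence an operator of finite range. Infinite range is accessible when the potential is a cosine, since the Aubry dual is then a Schrödinger operator; see [HP] and [GJYZ]. If neither the hopping symbol nor the potential is a trigonometric polynomial, there is no transfer matrix on either side. The same is true of Floquet operators such as the kicked Harper operator. To our knowledge it has been open whether quantization, the description of the spectrum, and continuity hold in this generality.

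A second question concerns non-self-adjoint operators, and it is of interest even for finite range. In the examples computed by Sarnak [S], Boca [Bo] and Riedel [Ri], and in those treated through global theory in [WWYZ], one finds spectral curves. At a rational frequency, by contrast, the eigenvalue distribution can have a density with respect to area. Can it be two-dimensional at an irrational frequency?

Both questions will be settled for all matrices of analytic elements of the irrational rotation $C^*$-algebra. The Lyapunov exponent is replaced by the Fuglede–Kadison determinant, and both generators of the algebra are deformed at once. This two-parameter deformation was used for the almost Mathieu operator in [Ri].

The determinant function $\Phi$ is introduced in paragraph 1. Paragraph 2 contains the main step: differentiability of $\Phi$ at a single point implies invertibility there. Quantization then follows from an index formula (Theorem 2.4). The proof uses no cocycles. It does use Jitomirskaya's device of interpolating a determinant along an orbit [J], and the passage from determinants to Green's functions familiar from [BG] and [BJ2]. For Schrödinger operators, the acceleration was related to zeros of finite determinants by Han and Schlag [HS].

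In paragraph 3 it is shown that the potential of the Brown measure is touched from below by a harmonic function wherever it is finite. This yields the spectral arcs (Theorem 3.3). Together with Wolff's theorem on harmonic measure, it gives a negative answer to the second question (Theorem 3.5). In paragraph 4 the determinant is shown to be continuous at every irrational frequency. Consequently the Brown measure is the limiting eigenvalue distribution of the periodic approximants.

The later parts of Avila's theory, which concern almost reducibility and critical energies, are not addressed. The facts quoted from the literature are collected in an appendix.

## 1. The function $\Phi$

For real $\alpha$ put $\theta=2\pi\alpha$. Let $\mathcal A_\alpha$ be the universal $C^*$-algebra generated by unitaries $u,v$ with $vu=e^{i\theta}uv$. Fix $d\ge1$ and let $\mathcal M_\alpha=M_d(\mathcal A_\alpha)$. The formula
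$$\tau\Big(\sum a_{mn}v^nu^m\Big)=\operatorname{tr}a_{00},\qquad a_{mn}\in M_d(\mathbb C),$$
defines a faithful trace with $\tau(1)=d$. For $c\in\mathcal M_\alpha$ and $\eta>0$ let
$$L_\eta(c)=\tfrac12\,\tau\log(c^*c+\eta),\qquad L(c)=\inf_{\eta>0}L_\eta(c)\in[-\infty,\infty).$$
Thus $L$ is the logarithm of the Fuglede–Kadison determinant. Its properties are listed in A1.

For $r>0$ let $\mathcal W_r$ be the Banach $*$-algebra of elements $a=\sum a_{mn}v^nu^m$ with
$$\|a\|_r=\sum\|a_{mn}\|e^{r(|m|+|n|)}<\infty .$$
An element is *analytic* if it belongs to some $\mathcal W_r$. Examples are $f(u)+g(v)$ and $e^{if(u)}e^{ig(v)}$, where $f$ and $g$ are holomorphic near the unit circle.

Let $Q_r=(-r,r)^2$. For $a\in\mathcal W_r$ and $t\in\mathbb C^2$ with $\operatorname{Re}t\in Q_r$, put
$$a(t)=\sum a_{mn}e^{mt_1+nt_2}v^nu^m .$$
This depends holomorphically on $t$. For real $t$ we have
$$(ab)(t)=a(t)b(t),\qquad (a^*)(t)=a(-t)^*. \tag{1.1}$$
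The function to be studied is
$$\Phi_a(t)=L(a(t)),\qquad t\in Q_r .$$

**1.1 Lemma.** *Either $\Phi_a\equiv-\infty$, or $\Phi_a$ is finite and convex on $Q_r$. Moreover,*
$$\Phi_{a^*a}(t)=\Phi_a(t)+\Phi_a(-t).$$

**Proof:** For complex $t$, the element $a(t)$ is the image of $a(\operatorname{Re}t)$ under a trace preserving automorphism. So $L(a(t))$ depends only on $\operatorname{Re}t$. By A1 it is plurisubharmonic or identically $-\infty$, which gives the first claim. The second follows from (1.1) and A1. ∎

From now until paragraph 4, $\alpha$ is irrational. For $x\in\mathbb R$ define a representation $\pi_x$ of $\mathcal M_\alpha$ on $\ell^2(\mathbb Z,\mathbb C^d)$ by
$$(\pi_x(u)\xi)_k=\xi_{k-1},\qquad(\pi_x(v)\xi)_k=e^{i(x+k\theta)}\xi_k .$$
It is faithful, since $\mathcal M_\alpha$ is simple. The $d\times d$ blocks of $\pi_x(a)$ are
$$\pi_x(a)_{jk}=\sum_n a_{j-k,n}\,e^{in(x+j\theta)}. \tag{1.2}$$
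For every $c\in\mathcal M_\alpha$ and every $k$,
$$\frac1{2\pi}\int_0^{2\pi}\operatorname{tr}\pi_x(c)_{kk}\,dx=\tau(c). \tag{1.3}$$

The next lemma is a well-known instance of Connes' index pairing [C]. We include the proof.

**1.2 Lemma.** *If $t\in Q_r$ and $a(t)$ is invertible, then $\Phi_a$ is affine near $t$. Its partial derivatives at $t$ are the numbers $\tau(a(t)^{-1}\partial_ja(t))$, $j=1,2$, and these are integers.*

**Proof:** Replacing $a$ by $a(t)$ and decreasing $r$, we may assume $t=0$. By A1, $L(a(s))$ is pluriharmonic for small complex $s$. Since it depends only on $\operatorname{Re}s$, it is affine. Its partial derivatives are the real parts of the stated numbers.

Let $P$ be the projection onto the sites $k\ge0$. Then
$$[P,\pi_x(a)]=\sum_{m,n}\pi_x(a_{mn}v^nu^m)D_m,\qquad D_m=\pi_x(u)^{-m}P\pi_x(u)^m-P .$$
The operator $D_m$ is $\operatorname{sgn}m$ times the projection onto a set of $|m|$ sites. So the series converges in trace norm, and (1.3) gives
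$$\frac1{2\pi}\int_0^{2\pi}\operatorname{Tr}\big(\pi_x(a)^{-1}[P,\pi_x(a)]\big)\,dx=\sum_{m,n}m\,\tau(a^{-1}a_{mn}v^nu^m)=\tau(a^{-1}\partial_1a(0)).$$
By A2 the integrand is an integer. It is continuous in $x$, and hence constant. This settles $j=1$. Exchanging $u$ and $v$, which replaces $\alpha$ by $-\alpha$, settles $j=2$. ∎

For $c\in\mathcal M_\alpha$ let $c_N(x)$ be the compression of $\pi_x(c)$ to the sites $0,\dots,N-1$. We need two standard estimates of Szegő type.

**1.3 Lemma.** *(a) For every $\eta>0$,*
$$\frac1{2N}\log\det\big(c_N(x)^*c_N(x)+\eta\big)\longrightarrow L_\eta(c)\qquad(N\to\infty),$$
*uniformly for $x\in\mathbb R$ and for $c$ in a norm compact subset of $\mathcal M_\alpha$.*

*(b) If $b\ge0$, then for every $N$ there is a real $x_0$ with $\det b_N(x_0)\ge e^{NL(b)}$.*

**Proof:** (a) By the Weierstrass theorem, it suffices to prove
$$N^{-1}\operatorname{Tr}p\big(c_N(x)^*c_N(x)\big)\to\tau(p(c^*c))$$
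with the same uniformity for each polynomial $p$. On bounded sets both sides are Lipschitz in $c$, uniformly in $N$ and $x$. So it is enough to consider a single $c$ with a finite Fourier expansion.

Put $f=p(c^*c)$. The diagonal blocks of $p(c_N(x)^*c_N(x))$ and $f_N(x)$ agree, except for a bounded number near the two ends. By (1.2),
$$N^{-1}\operatorname{Tr}f_N(x)=\sum_n\operatorname{tr}f_{0n}\cdot\frac1N\sum_{k=0}^{N-1}e^{in(x+k\theta)} .$$
Since $\alpha$ is irrational, this tends to $\operatorname{tr}f_{00}=\tau(f)$ uniformly in $x$.

(b) Let $(e_j)$ be an orthonormal basis of eigenvectors of $b_N(x)$. Jensen's inequality gives
$$\log\det(b_N(x)+\eta)=\sum_j\log\langle\pi_x(b+\eta)e_j,e_j\rangle\ge\sum_j\langle\pi_x(\log(b+\eta))e_j,e_j\rangle .$$
By (1.3) the mean of the right side is $N\tau\log(b+\eta)\ge NL(b)$. Hence $\max_x\det(b_N(x)+\eta)\ge e^{NL(b)}$. Now let $\eta\to0$. ∎

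## 2. Differentiability and invertibility

Call $q\ge1$ a *denominator* if $|\alpha-p/q|<q^{-2}$ for some $p$ prime to $q$. There are infinitely many denominators.

**2.1 Lemma.** *Let $\delta>0$. The following holds for every sufficiently large denominator $q$. Let $D$ be $2\pi$-periodic and holomorphic near the strip $|\operatorname{Im}x|\le\delta$. Suppose that $|D|\le e^{3\delta q/1000}$ on the strip, and that $|D(x_0)|\ge1$ for some real $x_0$. Then for every real $x$ there is an integer $k$ with*
$$q\le k<2q,\qquad |D(x-k\theta)|\ge e^{-7\delta q/1000}.$$

**Proof:** Modulo $2\pi$, the $q$ points $x-k\theta$ arise from $q$ equally spaced points by displacements smaller than $2\pi/q$. So they meet every closed interval of length $h=6\pi/q$.

Let $n=\lfloor\delta q/200\rfloor$. Choose real numbers $s_1,\dots,s_n$, each congruent to one of these points, with
$$(2j-1)h\le s_j-x_0\le2jh .$$
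Then $|s_j-s_l|\ge|j-l|h$ and $|s_j-x_0|\le2nh<\delta/5$.

Let $R$ be the polynomial of degree less than $n$ which agrees with $D$ at $s_1,\dots,s_n$. Hermite's formula reads
$$D(x_0)-R(x_0)=\frac1{2\pi i}\oint_{|\zeta-x_0|=\delta}\frac{D(\zeta)}{\zeta-x_0}\prod_{j=1}^n\frac{x_0-s_j}{\zeta-s_j}\,d\zeta .$$
The right side has modulus at most $e^{3\delta q/1000}4^{-n}$. Since $0.006<(\log4)/200<0.007$, this is less than $1/2$ for large $q$. Thus $|R(x_0)|\ge1/2$.

On the other hand,
$$\prod_{l\ne j}\frac{|x_0-s_l|}{|s_j-s_l|}\le\prod_{l\ne j}\frac{2l}{|j-l|}=2^{n-1}\binom nj .$$
Lagrange's formula therefore gives $|R(x_0)|\le\frac12\,4^n\max_j|D(s_j)|$. It follows that
$$\max_j|D(s_j)|\ge4^{-n}\ge e^{-7\delta q/1000}. \qquad ∎$$

**2.2 Lemma.** *Let $b\in\mathcal W_r$ be positive, with $\Phi_b(0)=0$ and $\Phi_b(t)=o(|t|)$ as $t\to0$. Then there is a $\delta\in(0,r)$ such that the following holds for all large denominators $q$. For every real $x$ there is a $k$, $q\le k<2q$, such that $b_{3q}(x-k\theta)$ has an inverse $G$ whose blocks satisfy*
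$$\|G_{jl}\|\le e^{\delta q/100}\,e^{-\delta|j-l|}.$$

**Proof:** Choose $\delta$ so that $\Phi_b\le\delta/4000$ on $[-\delta,\delta]^2$. The continuous functions $L_\eta(b(t))$ decrease to the continuous function $\Phi_b(t)$ as $\eta\downarrow0$. By Dini's theorem there is an $\eta\in(0,1)$ with $L_\eta(b(t))\le\delta/2000$ on this square.

Let $N=3q$, and let $B=b(t)_N(x)$ with $t$ in the square and $x$ real. For large $q$, Lemma 1.3(a) gives
$$\det(B^*B+\eta)^{1/2}\le\eta^{1/2}e^{\delta N/1000}$$
for all these $t$ and $x$. The norm of the adjugate of $B$ is the product of all singular values of $B$ except a smallest one. Hence
$$|\det B|\le e^{3\delta q/1000},\qquad\|\operatorname{adj}B\|\le e^{3\delta q/1000}. \tag{2.1}$$

Formula (1.2) extends $b_N(x)$ holomorphically to $|\operatorname{Im}x|<r$. It also shows that, for real $x$ and $y$,
$$b_N(x+iy)=b(0,-y)_N(x),\qquad b(t_1,0)_N(x)=W\,b_N(x)\,W^{-1}, \tag{2.2}$$
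where $W$ is multiplication by $e^{t_1j}$ at the site $j$.

Let $D(x)=\det b_N(x)$. By (2.1), the first identity in (2.2), and Lemma 1.3(b), this function satisfies the hypotheses of Lemma 2.1. Given $x$, choose $k$ as in that lemma, and let $G=b_N(x-k\theta)^{-1}$.

Conjugation by $W$ does not change the determinant. So Cramer's rule, (2.1), and the second identity in (2.2) give
$$\|WGW^{-1}\|\le e^{3\delta q/1000}e^{7\delta q/1000}=e^{\delta q/100}\qquad\text{for }t_1=\pm\delta .$$
The $(j,l)$ block of $WGW^{-1}$ is $e^{t_1(j-l)}G_{jl}$, and the claim follows. ∎

**2.3 Proposition.** *If $a\in\mathcal W_r$, and $\Phi_a$ is finite and differentiable at $0$, then $a$ is invertible.*

**Proof:** After multiplying $a$ by a positive constant, we may assume $\Phi_a(0)=0$. Let $b=a^*a$. In the identity of Lemma 1.1 the linear terms cancel, so $\Phi_b(t)=o(|t|)$. Take $\delta$ and $q$ as in Lemma 2.2, and put $K=e^{\delta q/100}$. We identify $b$ with $\pi_0(b)$ and write $b_{lm}$ for its blocks.

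Fix a site $j$. Lemma 2.2, applied with $x=j\theta$, gives an interval
$$J=\{j-k,\dots,j-k+3q-1\}$$
such that the compression of $b$ to $J$ has an inverse $G$ with $\|G_{jl}\|\le Ke^{-\delta|j-l|}$. Every site outside $J$ has distance greater than $q$ from $j$.

For $\xi\in\ell^2(\mathbb Z,\mathbb C^d)$ we have
$$\xi_j=\sum_{l\in J}G_{jl}(b\xi)_l-\sum_{l\in J}\sum_{m\notin J}G_{jl}b_{lm}\xi_m .$$
Since $\sum_l\|b_{lm}\|e^{\delta|l-m|}\le\|b\|_r$, it follows that
$$|\xi_j|\le K\sum_le^{-\delta|j-l|}|(b\xi)_l|+K\|b\|_r\sum_{|m-j|>q}e^{-\delta|j-m|}|\xi_m| .$$
This holds for every $j$. With $S=\sum_{l\in\mathbb Z}e^{-\delta|l|}$, Young's inequality gives
$$\|\xi\|\le KS\,\|b\xi\|+\|b\|_r\,S\,e^{-99\delta q/100}\,\|\xi\| .$$
For large $q$ the last coefficient is less than $1/2$. So the positive operator $\pi_0(b)$ is bounded below, and $b$ is invertible in $\mathcal M_\alpha$.

Now $w=ab^{-1/2}$ is an isometry, and $\tau(1-ww^*)=0$. Since $\tau$ is faithful, $w$ is unitary. Hence $a$ is invertible. ∎

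We come to the main result.

**2.4 Theorem.** *Let $\alpha$ be irrational and $a\in\mathcal W_r$. If $L(a)=-\infty$, then $a(t)$ is invertible for no $t\in Q_r$. Otherwise the following hold.*

*(a) For $t\in Q_r$, the element $a(t)$ is invertible if and only if $\Phi_a$ is differentiable at $t$.*

*(b) For every $r'<r$ there are a finite set $F\subset\mathbb Z^2$ and real numbers $c_\nu$ such that*
$$\Phi_a(t)=\max_{\nu\in F}\,(c_\nu+\nu\cdot t),\qquad t\in Q_{r'} .$$

**Proof:** The first assertion follows from Lemma 1.1, because $L$ is finite on invertible elements. Since $a(t)$ is analytic, (a) follows from Lemma 1.2 and Proposition 2.3.

The convex function $\Phi_a$ is Lipschitz on $Q_{r'}$ and differentiable on a dense subset. By (a) and Lemma 1.2, its gradients on that subset lie in $\mathbb Z^2$. So they form a finite set $F$.

Two supporting affine functions with the same gradient coincide. Thus each $\nu\in F$ determines a single supporting function $c_\nu+\nu\cdot t$. The maximum of these functions agrees with $\Phi_a$ on a dense subset of $Q_{r'}$, and hence on all of it. ∎

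The theorem also determines the decay of the Green's function.

**2.5 Corollary.** *Let $a\in\mathcal W_r$ be invertible, and let $g_{mn}$ be the Fourier coefficients of $a^{-1}$. Let $C$ be the component containing $0$ of the open set where $\Phi_a$ is differentiable. Then, for $t\in Q_r$,*
$$\sum\|g_{mn}\|e^{mt_1+nt_2}<\infty\iff t\in C .$$

**Proof:** The function $a(t)^{-1}$ is holomorphic for $\operatorname{Re}t\in C$. Its Fourier coefficients equal $g_{mn}e^{mt_1+nt_2}$ for imaginary $t$, and therefore throughout this tube. They are bounded in $(m,n)$ for each $t\in C$. Since $C$ is open, they are summable.

Conversely, the set of $t\in Q_r$ at which the series converges is convex and contains $0$. At each of its points, multiplication of Fourier series shows that $\sum g_{mn}e^{mt_1+nt_2}v^nu^m$ is an inverse of $a(t)$. By Lemma 1.2 this set lies in $C$. ∎

## 3. Spectrum and Brown measure

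Fix $a\in\mathcal W_r$ and put
$$U(z)=L(a-z),\qquad Z=\{z\in\mathbb C: U(z)=-\infty\}.$$
The function $U$ is subharmonic, so $Z$ is polar. The *Brown measure* of $a$ is
$$\mu_a=\frac1{2\pi}\Delta U .$$
For self-adjoint $a$ it is the density of states. By Lemma 1.1, the set $Z$ does not change when $a$ is replaced by $a(t)$.

Let $t\in Q_r$ have rational coordinates, and let $\Omega$ be a component of $\mathbb C\setminus Sp(a(t))$. By Lemma 1.2, the gradient of $\Phi_{a-z}$ at $t$ is a continuous $\mathbb Z^2$-valued function of $z\in\Omega$. So it equals a constant $\nu$. By A1 the function
$$h(z)=L(a(t)-z)-\nu\cdot t$$
is harmonic on $\Omega$. Let $\mathcal H$ be the family of all triples $(\Omega,\nu,h)$ obtained in this way. It is countable.

**3.1 Lemma.** *For every $(\Omega,\nu,h)\in\mathcal H$,*
$$L(a(s)-z)\ge h(z)+\nu\cdot s\qquad(z\in\Omega,\ s\in Q_r). \tag{3.1}$$
*For every $s\in Q_r$ and $z\notin Z$ there is a triple with $z\in\Omega$ for which equality holds. If in addition $z\in Sp(a(s))$, there are two such triples with different $\nu$.*

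**Proof:** As a function of $s$, the right side of (3.1) supports the convex function $\Phi_{a-z}$ at the point $t$ defining the triple. This proves the inequality.

Now fix $s$ and $z\notin Z$. By Theorem 2.4, on a small square about $s$ the function $\Phi_{a-z}$ is a maximum of finitely many affine functions, all of which agree with it at $s$. We may discard those which do not agree with it on a nonempty open set. If $z\in Sp(a(s))$, then $\Phi_{a-z}$ is not differentiable at $s$, so at least two remain, with different gradients.

For each remaining function, choose a rational point $t$ in such an open set. By Theorem 2.4(a), $z\notin Sp(a(t))$. The triple determined by $t$ and $z$ gives equality in (3.1). ∎

For $z\notin Z$ let $\Pi(z)$ be the set of subgradients of $\Phi_{a-z}$ at $0$. It is the convex hull of finitely many lattice points, and it takes the place of Avila's acceleration. The following is the counterpart of his stratified analyticity theorem.

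**3.2 Corollary.** *Every $z_0\notin Z$ has a neighborhood carrying a harmonic function $h\le U$ such that $U(z)=h(z)$ whenever $\Pi(z)=\Pi(z_0)$. In particular, $U:\mathbb C\to[-\infty,\infty)$ is continuous.*

**Proof:** Take a triple giving equality in (3.1) for $s=0$ and $z=z_0$. Then $h\le U$ on $\Omega$, and $\nu\in\Pi(z_0)$.

If $z\in\Omega$ and $\nu\in\Pi(z)$, then both $U(z)+\nu\cdot s$ and $h(z)+\nu\cdot s$ support $\Phi_{a-z}$. They have the same gradient, so $U(z)=h(z)$.

Thus $U$ is lower semicontinuous off $Z$. Being subharmonic, it is upper semicontinuous everywhere. ∎

**3.3 Theorem.** *There are countably many lines in $\mathbb R^2$, each with rational direction, such that the following holds. For every $s\in Q_r$ outside these lines, $Sp(a(s))$ is contained in the union of the polar set $Z$ and countably many real analytic arcs. In particular it has area zero.*

**Proof:** Consider two triples $(\Omega,\nu,h)$ and $(\Omega',\nu',h')$ with $\nu\ne\nu'$, together with a component $\Omega_0$ of $\Omega\cap\Omega'$. There are countably many such choices. By Lemma 3.1, every $z\in Sp(a(s))\setminus Z$ satisfies
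$$z\in\Omega_0,\qquad h(z)-h'(z)=(\nu'-\nu)\cdot s \tag{3.2}$$
for one of them.

If $h-h'$ is constant on $\Omega_0$, then (3.2) confines $s$ to a line with rational direction, which we exclude. Otherwise (3.2) defines a level set of a nonconstant harmonic function. Such a set is covered by countably many real analytic arcs. ∎

For the Brown measure no exceptional parameters are needed. This rests on the next lemma, which combines a classical comparison argument of potential theory with Wolff's theorem. By *length* we mean one-dimensional Hausdorff measure.

**3.4 Lemma.** *Let $w\ge0$ be continuous and subharmonic on an open set $\Omega\subset\mathbb C$, and let $\mu=\frac1{2\pi}\Delta w$. Then the restriction of $\mu$ to $\{w=0\}$ is concentrated on a Borel set of $\sigma$-finite length.*

**Proof:** It suffices to consider $K=\{w=0\}\cap\overline B_1$, where $B_1$ and $B_2$ are open discs with $\overline B_1\subset B_2$ and $\overline B_2\subset\Omega$. If $K$ is polar, it has length zero, and there is nothing to prove.

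Otherwise let $\omega$ be the equilibrium measure of $K$, and put
$$g(z)=\int\log|z-\zeta|\,d\omega(\zeta)-\log\operatorname{cap}K .$$
By A3, $g\ge0$, and $g$ vanishes on $K\setminus K_0$ for some polar Borel set $K_0$. Also $g$ is harmonic off $K$ and positive on $\partial B_2$.

Choose $C>0$ with $w\le Cg$ on $\partial B_2$. The function $w-Cg$ is subharmonic on $B_2\setminus K$, and its upper limit at every boundary point is at most $0$. Hence $w\le Cg$ throughout $B_2$.

Let $z\in K\setminus K_0$, so that $w(z)=g(z)=0$. Write $B(z,\rho)$ for closed discs. Jensen's formula gives, for all small $\varepsilon>0$,
$$\int_0^\varepsilon\mu(B(z,\rho))\frac{d\rho}\rho=\frac1{2\pi}\int_0^{2\pi}w(z+\varepsilon e^{i\varphi})\,d\varphi\le C\int_0^\varepsilon\omega(B(z,\rho))\frac{d\rho}\rho<\infty .$$
Therefore $\mu(B(z,\rho))\le C\omega(B(z,\rho))$ for arbitrarily small $\rho$.

Let $E\subset K\setminus K_0$ be Borel, and let $O\supset E$ be open. By Vitali's covering theorem (A3), $\mu$-almost all of $E$ is covered by disjoint discs of this kind contained in $O$. Thus $\mu(E)\le C\omega(O)$. Taking the infimum over $O$, we get $\mu(E)\le C\omega(E)$.

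By Wolff's theorem (A3), $\omega$ is concentrated on a Borel set $F$ of $\sigma$-finite length. So the restriction of $\mu$ to $K$ is concentrated on $F\cup K_0$. ∎

**3.5 Theorem.** *Let $\alpha$ be irrational. The Brown measure of every analytic element of $M_d(\mathcal A_\alpha)$ is concentrated on a Borel set of $\sigma$-finite length. In particular it is singular with respect to area.*

**Proof:** By Lemma 3.1 with $s=0$, the set $\mathbb C\setminus Z$ is covered by the countably many sets
$$\{z\in\Omega: U(z)=h(z)\},\qquad(\Omega,\nu,h)\in\mathcal H .$$
On $\Omega$, the function $w=U-h$ is nonnegative and subharmonic, and $\frac1{2\pi}\Delta w=\mu_a$. It is continuous by Corollary 3.2. So Lemma 3.4 applies to each of these sets. The remaining set $Z$ is polar and has length zero. ∎

**Remarks.** 1) The exceptional lines in Theorem 3.3 do occur. Let $a=u+v$. The growth of $\|a(t)-z\|$ allows only the gradients $(1,0)$, $(0,1)$ and $(0,0)$ in Theorem 2.4. Considering the regions where one term of $a(t)-z$ dominates, we obtain
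$$\Phi_{a-z}(t)=\max\{t_1,\ t_2,\ \log|z|\}.$$
So $Sp(a(t))$ is a circle if $t_1\ne t_2$ and a closed disc if $t_1=t_2$. In both cases the Brown measure lies on a circle. This example is known; see [FJLX].

2) Let $a=u+u^*+\beta(v+v^*)$ with $\beta>1$. Then $\Phi_{a-z}$ is even, so its minimum is $U(z)$. The same reasoning gives
$$\Phi_{a-z}(t)=\max\{|t_1|,\ \log\beta+|t_2|,\ U(z)\}.$$
For $t_2>0$ the spectrum of $a(0,t_2)$ is therefore the level set $U=\log\beta+t_2$. This was obtained under a diophantine condition in [Ri, Proposition 2.12].

3) Analyticity cannot be replaced by continuity in Theorem 3.5. Take $a=f(v)$, where $f$ is a closed Peano curve carrying Haar measure to the area measure of a square.

## 4. Rational approximation

We now let the frequency vary. A family $(a_{mn})$ with $\|a\|_r<\infty$ defines an element of $\mathcal M_\alpha$ for every real $\alpha$, and Lemma 1.1 holds for all of them.

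**4.1 Theorem.** *Let $\alpha_k$ be real numbers converging to an irrational number $\alpha$. Let $a_k\in\mathcal M_{\alpha_k}$ and $a\in\mathcal M_\alpha$ be such that the coefficients of $a_k$ converge to those of $a$ in the norm $\|\cdot\|_r$, with $\|a\|_r<\infty$. Then $L(a_k)\to L(a)$ in $[-\infty,\infty)$.*

**Proof:** Fix $t\in Q_r$. The elements $a_k(t)$ are uniformly bounded. The moments of $a_k(t)^*a_k(t)$ are absolutely convergent sums of products of coefficients and powers of $e^{2\pi i\alpha_k}$, so they converge to those of $a(t)^*a(t)$. Hence
$$\tau f\big(a_k(t)^*a_k(t)\big)\to\tau f\big(a(t)^*a(t)\big) \tag{4.1}$$
for every continuous $f$. In particular $\limsup L(a_k)\le L_\eta(a)$ for all $\eta>0$. This settles the case $L(a)=-\infty$.

Suppose that $L(a)$ is finite. In the algebra of bounded sequences in $\prod_k\mathcal M_{\alpha_k}$, taken modulo null sequences, the two sequences of generators satisfy the defining relation of $\mathcal A_\alpha$. This gives a unital homomorphism from $\mathcal M_\alpha$ to that algebra. It sends $a(t)$ to the class of $(a_k(t))$.

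Thus, if $a(t)$ is invertible, the $a_k(t)$ have uniformly bounded inverses for large $k$. Then (4.1) gives $\Phi_{a_k}(t)\to\Phi_a(t)$. By Theorem 2.4 this holds for a dense set of $t\in Q_r$.

In particular, $\Phi_{a_k}$ is finite and convex for large $k$. Convex functions which converge to a finite convex function on a dense subset of $Q_r$ converge to it everywhere. Now take $t=0$. ∎

For a reduced fraction $p/q$ and $y\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, define a representation $\rho_y$ of $\mathcal M_{p/q}$ on $\ell^2(\mathbb Z/q\mathbb Z,\mathbb C^d)$ by
$$(\rho_y(u)\xi)_j=e^{iy_1}\xi_{j-1},\qquad(\rho_y(v)\xi)_j=e^{iy_2+2\pi ijp/q}\xi_j .$$
Let $dy$ be normalized Haar measure. The average over $y$ of the traces $q^{-1}\operatorname{Tr}\circ\rho_y$ is $\tau$. Each of them agrees with $\tau$ on the terms $a_{mn}v^nu^m$ with $|m|,|n|<q$.

**4.2 Corollary.** *In Theorem 4.1 let $\alpha_k=p_k/q_k$ be reduced fractions. Let $\mu_{k,y}$ assign mass $1/q_k$ to each eigenvalue of the matrix $\rho_y(a_k)$, counted with algebraic multiplicity. Then, for every continuous function $\varphi$ on $\mathbb C$,*
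$$\int_{\mathbb T^2}\Big|\int\varphi\,d\mu_{k,y}-\int\varphi\,d\mu_a\Big|\,dy\longrightarrow0 .$$

**Proof:** The logarithmic potential of $\mu_{k,y}$ is
$$U_k(z,y)=q_k^{-1}\log|\det\rho_y(a_k-z)| .$$
Fix $z\notin Z$. Since $q_k\to\infty$, the argument for (4.1) applies to $a_k-z$ and the traces $q_k^{-1}\operatorname{Tr}\circ\rho_y$, uniformly in $y$. Hence
$$\limsup_k\ \sup_yU_k(z,y)\le U(z).$$
By Theorem 4.1,
$$\int U_k(z,y)\,dy=L(a_k-z)\to U(z).$$
Together these give $\int|U_k(z,y)-U(z)|\,dy\to0$.

All the measures in question have mass $d$ and are supported in a fixed disc. So their potentials are uniformly bounded in $L^2(B)$ for every disc $B$. Since $Z$ has area zero, uniform integrability gives $U_k\to U$ in $L^1(B\times\mathbb T^2)$.

Integrating against $\Delta\varphi$ proves the claim for smooth $\varphi$ of compact support. The general case follows by uniform approximation. ∎

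**Remark.** Theorem 3.5 fails for every rational frequency. The eigenvalues of $\rho_y(u+v)$ are the $q$-th roots of $e^{iqy_1}+e^{iqy_2}$. So the Brown measure of $u+v$ in $\mathcal A_{p/q}$ is absolutely continuous with respect to area.

## Appendix

The following published results have been used.

**A1.** Let $\mathcal M$ be a unital $C^*$-algebra with a faithful finite trace $\tau$. Then
$$L(cc')=L(c)+L(c'),\qquad L(c^*)=L(c).$$
If $f$ is a holomorphic $\mathcal M$-valued function on a domain in $\mathbb C^n$, then $L(f)$ is plurisubharmonic or identically $-\infty$. Where $f$ is invertible, $L(f)$ is pluriharmonic and
$$dL(f)=\operatorname{Re}\tau(f^{-1}df).$$
The measure $\mu_c=\frac1{2\pi}\Delta_zL(c-z)$ has mass $\tau(1)$ and is supported in $Sp(c)$. It satisfies
$$L(c-z)=\int\log|z-\zeta|\,d\mu_c(\zeta).$$
See [FK] and [Br].

**A2.** Let $g$ be an invertible operator on a Hilbert space, and let $P$ be an orthogonal projection such that $[P,g]$ is of trace class. Then $PgP$ is Fredholm on the range of $P$, with index $-\operatorname{Tr}(g^{-1}[P,g])$. This is Calderón's formula
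$$\operatorname{ind}T=\operatorname{Tr}(1-ST)-\operatorname{Tr}(1-TS),$$
applied on the range of $P$ with $T=PgP$ and $S=Pg^{-1}P$.

**A3.** Polar Borel subsets of the plane have length zero. Let $K\subset\mathbb C$ be compact and not polar, with equilibrium measure $\omega$. By Frostman's theorem, the function
$$\int\log|z-\zeta|\,d\omega(\zeta)-\log\operatorname{cap}K$$
is nonnegative and vanishes on $K$ outside a polar Borel set. It is positive on the unbounded component of $\mathbb C\setminus K$, and $\omega$ is the harmonic measure of that component with pole at infinity [Ra].

Wolff's theorem [W], which sharpens [JW], states that planar harmonic measure is concentrated on a Borel set of $\sigma$-finite length.

Vitali's covering theorem [M, Theorem 2.8] is used in the following form. Let $\mu$ be a Radon measure, and suppose that each point of a set $E$ is the center of arbitrarily small discs from a given family of closed discs. Then a countable disjoint subfamily covers $\mu$-almost all of $E$.
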